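\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bool}{\{0,1\}}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\begin{center}
{\huge One Layer of Parity Gates Is Not Enough}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\noindent\small
{\bf Abstract.}~
We prove that polynomial-size constant-depth circuits with one layer of parity gates, placed anywhere, are weaker than those with two: $\AC\circ\oplus\circ\AC\neq\AC[\oplus]$. This is the first level of an infinite hierarchy. For every $h$ we give a read-once formula of depth $2h+1$ that requires size $2^{\Omega((\log n)^{(h+1)/(g+1)})}$ when at most $g<h$ layers of $\land/\lor$ gates may lie between parity gates. Any constant number of further $\land/\lor$ layers is allowed above and below. The bound holds on average, and it is optimal whenever $g+1$ divides $h+1$. The proof is a dimension count with a $2$-adic notion of degree.
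\end{quote}

\section{Introduction}

How many layers of parity gates does a constant-depth circuit need? At quasipolynomial size, one is enough. The depth reduction of Allender and Hertrampf~\cite{All89,AH94}, which builds on Razborov~\cite{Raz87} and Toda~\cite{Tod91}, turns every polynomial-size $\AC[\oplus]$ circuit into an $\AC\circ\oplus\circ\AC$ circuit of size $2^{(\log n)^{O(1)}}$. To show that this blow-up is necessary, one needs a lower bound for a function that itself lies in $\AC[\oplus]$. The usual methods do not provide one.
\begin{enumerate}
\item \emph{Polynomial approximation}~\cite{Raz87,Smo87} separates depth $d$ from depth $d+1$ in $\AC[\oplus]$~\cite{LSSTV19}. But a fixed function in $\AC[\oplus]$ has approximators of polylogarithmic degree, so the method says nothing once the circuit is given a few more $\land/\lor$ layers.
\item \emph{Random restrictions}~\cite{Has86} simplify the gates below the parity layer, but not those above it.
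\item \emph{Multiparty communication} gives bounds of the form $n^{\Omega(\log n)}$ when the counting gates are few or sit at the top of the circuit~\cite{RW93,HM04,Vio07}.
\end{enumerate}

The difficulty already appears for $\AC\circ\oplus$ circuits computing inner product. G\"o\"os, Riazanov, Sofronova and Sokolov~\cite{GRSS23} named this problem, together with the communication polynomial hierarchy, as a reason to look for new lower-bound methods. Their top-down method has since been extended to all depths by Korten~\cite{Kor26}. Separately, Cao, Qi and Wang, and Kominers and Thaler, placed inner product outside the communication hierarchy using a theorem on the asymptotic spectrum of tensors~\cite{Ope26}; see the account in~\cite{Wun26}. This handles parity gates at the bottom. It does not reach parity gates in the middle, where a single such gate computes inner product.

In this paper we handle parity gates in the middle, and more generally in any band of consecutive layers. Our circuits have $\land,\lor,\oplus$ gates of unbounded fanin and free negations. The size counts gates and inputs. The \emph{span} of a circuit is the largest number of $\land/\lor$ gates on a path that starts and ends at $\oplus$-gates. For example, $\AC\circ\oplus\circ\AC$ circuits have span $0$.

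The hard function is a read-once formula. Fix $h\geq1$, let $D$ be a growing integer, and put $m=4^D$. With subscripts denoting fanin, define
\[
F_h~=~\oplus_{m^{h+2}}\circ\underbrace{(\land_D\circ\oplus_m)\circ\cdots\circ(\land_D\circ\oplus_m)}_{h\text{ times}}.
\]
It has span $h$ and $n=D^hm^{2h+2}$ variables, so $D=\Theta(\log n)$. Logarithms are in base $2$.

\begin{theorem}\label{thm:main}
Fix $0\leq g<h$. Every constant-depth circuit of span at most $g$ that agrees with $F_h$ on at least a $1/2+m^{-1/2}$ fraction of inputs has size
\[
2^{\Omega\left((\log n)^{(h+1)/(g+1)}\right)}.
\]
The implied constant depends only on $h$, and the bound holds up to depth $c\log n/\log\log n$ for some $c=c(h)>0$. Conversely, $F_h$ has circuits of span at most $g$, depth at most $2g+2$, and size $2^{O((\log n)^{\lceil(h+1)/(g+1)\rceil})}$.
\end{theorem}

We single out three cases. To our knowledge, no superpolynomial bound was known in any of them.
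\begin{itemize}
\item $(g,h)=(0,1)$. The formula $F_1$, of type $\oplus\circ\land\circ\oplus$, is the function of Razborov and Wigderson~\cite{RW93} with different fanins. Its $\AC\circ\oplus\circ\AC$ complexity is $n^{\Theta(\log n)}$. Hence two layers of parity gates are stronger than one.
\item $g=0$. With one parity layer, $F_h$ has complexity $2^{\Theta((\log n)^{h+1})}$. Hence the exponent in the Allender--Hertrampf reduction must grow linearly with the original depth, whatever constant depth the new circuit is allowed.
\item $g=h-1$. At polynomial size, each increase in span gives a strictly larger class.
\end{itemize}

The proof is elementary. It uses neither~\cite{Ope26} nor the top-down method. We do not separate $j$ parity layers from $j+1$ for $j\geq2$ when arbitrary constant depth is allowed \emph{between} the layers, and we leave this as an open problem.

\section{Proof overview}

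We first describe the method for inner product, where the whole calculation takes place on two variables. We then explain what is needed for the general case.

\subsection{Parities at the bottom via $2$-adic weights}

Every function $F\colon\bool^N\to\Q$ has a unique expansion $F=\sum_{T\subseteq[N]}F_T\,x^T$, where $x^T=\prod_{i\in T}x_i$. Let $v(c)$ be the exponent of $2$ in a nonzero rational $c$. For an integer parameter $k\geq1$, define the \emph{weight}
\[
\wt(F)~=~\max_{T\colon F_T\neq0}\big(|T|-k\cdot v(F_T)\big),\qquad \wt(0)=-\infty.
\]
This is the usual degree, except that each factor of $2$ in a coefficient pays for $k$ variables.

\begin{lemma}[Weights]\label{lem:weight}
We have $\wt(F+G)\leq\max\{\wt(F),\wt(G)\}$ and $\wt(FG)\leq\wt(F)+\wt(G)$, and $\wt(cF)=\wt(F)-k\,v(c)$ for $c\neq0$. Moreover, if $p_1,\ldots,p_q\colon\bool^N\to\bool$ have $\F_2$-degree at most $k$ and $Q$ is an integer polynomial of degree at most $K$, then $\wt(Q(p_1,\ldots,p_q))\leq kK$.
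\end{lemma}
\begin{proof}
The rules for sums and scalars follow from those for $v$. The rule for products follows by expanding $FG=\sum_{T,T'}F_TG_{T'}x^{T\cup T'}$. If $p$ has $\F_2$-degree at most $k$, then $(-1)^p=\prod_T(1-2x^T)$, with the product over the monomials of $p$. Every factor has weight at most $0$, so $(-1)^p$ does too. The $0/1$-valued function $p=(1-(-1)^p)/2$ therefore has weight at most $k$. The last statement follows.
\end{proof}

Take $k=1$. An $\AC$ circuit of size $s$ is approximated by an integer polynomial of degree $K=(\log s)^{O(1)}$. So an $\AC\circ\oplus$ circuit for inner product gives a function $P$ of weight at most $K$ that equals $U=\prod_{b=1}^B(1-2x_by_b)$ on a set $S$ containing most inputs. If $F$ is supported on $S$, then $UF=PF$. Thus, on a subspace of nearly full dimension, multiplying by $U$ raises the weight by at most $K$.

Now consider a single factor $U_0=1-2xy$ and the following basis for the functions of $x$ and $y$.
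\[
\begin{array}{c|cccc}
e&1&1-2xy&x&y\\ \hline
U_0e&1-2xy&1&x-2xy&y-2xy\\
\wt(U_0e)-\wt(e)&+1&-1&0&0
\end{array}
\]
Products of these functions over the $B$ pairs form a basis for all functions. Under multiplication by $U$, the weight of a random product changes by a sum of $B$ independent steps. If $K=o(\sqrt B)$, almost half of the products gain more than $K$. We will see that this gain passes to their linear combinations. So there is a subspace of almost half the full dimension on which $U$ raises the weight by more than $K$. The two subspaces must share a nonzero function, a contradiction.

\begin{remark}[Origins]
Counting dimensions of functions on the agreement set is Smolensky's idea~\cite{Smo87,Smo93}. Trading powers of $2$ against $\F_2$-degree goes back to the divisibility theorems of Ax and McEliece~\cite{Ax64,McE72}. Congruences modulo powers of $2$ also appear, in a different role, in~\cite{Wun26}.
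\end{remark}

\subsection{Parities in the middle via leading forms}

\paragraph{Challenge 1: Three parts, three tools.}
Neither the layers below the parity gates nor those above them may affect the exponent of the lower bound. We remove the lower layers by a random restriction, as in~\cite{RW93,HM04}. We approximate the middle band over $\F_2$, with degree $k\approx(\log s)^{g+1}/\log n$. We approximate the upper layers over $\mathbb{Z}$, with degree $K$. These two degrees face separate constraints. Only $k$ has to be smaller than the degree of $F_h$. The degree $K$ competes with the top fanin of $F_h$, which is polynomial in $n$.

\paragraph{Challenge 2: Degrees beyond $\log n$.}
We must replace $xy$ by a function $A$ of degree at least $2k$. A conjunction of $2k$ variables is nonzero too rarely once $k\gg\log n$. The right measure of $A$ is the following.

Let $A\colon\bool^r\to\bool$ have $\F_2$-degree $\Delta\geq1$. Its \emph{leading form} $\widehat A$ is the sum of its monomials of degree $\Delta$, viewed in the graded algebra $\Lambda=\F_2[x_1,\ldots,x_r]/(x_1^2,\ldots,x_r^2)$. Define
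\[
\rho(A)~=~2^{-r}\cdot\operatorname{rank}\big(\text{multiplication by $\widehat A$ on $\Lambda$}\big).
\]
We prove our main lemma in Section~\ref{sec:key}. Its bound does not depend on $k$.

\begin{lemma}[Low weight implies low agreement]\label{lem:key}
Let $k,K,B\geq1$ be integers, let $A\colon\bool^r\to\bool$ have $\F_2$-degree at least $2k$, and let $f=\oplus_B\circ A$. Every $P\colon\bool^{Br}\to\Q$ with $\wt(P)\leq kK$ satisfies
\[
\Pr_x\big[P(x)=(-1)^{f(x)}\big]~\leq~\frac12+(K+1)\sqrt{\frac{r+1}{8\rho(A)B}}.
\]
\end{lemma}

\paragraph{Challenge 3: Keeping the rank large.}
Write $F_h=\oplus_{m^{h+2}}\circ A_h\circ\oplus_m$, where $A_1=\land_D$ and $A_{j+1}=\land_D\circ\oplus_m\circ A_j$. The function $A_h$ has $D^hm^{h-1}$ variables. Each $\land$-layer multiplies the degree by $D$ but makes $\rho$ polynomially small. The $\oplus$-layer above it restores $\rho$ to a constant.

\begin{lemma}\label{lem:rank}
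The function $A_h$ has $\F_2$-degree $D^h$, and $\rho(A_h)\geq1/m$.
\end{lemma}

\section{Proof of Theorem~\ref{thm:main}}

We use two classical results. A \emph{$p$-random restriction} independently leaves each variable free with probability $p$ and otherwise sets it to a uniform bit.

\begin{lemma}[Switching lemma~\cite{Has86}]\label{lem:switch}
Under a $p$-random restriction, a DNF or CNF of width $w$ has decision tree depth more than $t$ with probability at most $(5pw)^t$.
\end{lemma}

\begin{lemma}[Probabilistic polynomials~\cite{Raz87,BRS91,Tar93}]\label{lem:poly}
Let $q\geq2$ and $\ell\geq1$. The $\lor$ of $q$ bits has a random polynomial over $\F_2$ of degree at most $\ell$, and a random polynomial over $\mathbb{Z}$ of degree $O(\ell\log q)$, each of which is correct on every fixed boolean input with probability at least $1-2^{-\ell}$. The same holds for $\land$.
\end{lemma}

Let $D$ be large in terms of $h$. Let $C$ be a circuit of span at most $g$, depth $d$ and size $s$ that agrees with $F_h$ on at least a $1/2+m^{-1/2}$ fraction of inputs. We derive a contradiction from the assumptions
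\[
\log s~\leq~\tfrac19\,D^{(h+1)/(g+1)}\qquad\text{and}\qquad d~\leq~c'D/\log D,
\]
where $c'=c'(h)>0$ is small. Set
\[
\ell=\lceil2\log s\rceil,\qquad t=\lceil8\log s/\log m\rceil,\qquad k=t\ell^g,\qquad K=(c_0\ell^2)^d,
\]
where $c_0$ is a large absolute integer constant. Since $s\geq n\geq m$ and $\log m=2D$, we have $\ell\leq3\log s$ and $t\leq9\log s/(2D)$. Therefore
\begin{equation}\label{eq:k}
2k~\leq~(9\log s)^{g+1}/D~\leq~D^h.
\end{equation}
Also $\ell\leq D^{h+1}$. For small $c'$ and large $D$ this gives
\begin{equation}\label{eq:small}
5\ell\leq m^{1/12},\qquad(10\ell)^d\leq m^{1/6},\qquad K\leq m^{1/3}.
\end{equation}

We divide the gates of $C$ into three classes.
\begin{itemize}
\item A gate is \emph{low} if its subcircuit contains no $\oplus$-gate. Inputs count as low.
\item A gate is \emph{high} if it is not low, is not a $\oplus$-gate, and has no path up to a $\oplus$-gate.
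\item All other gates are \emph{middle}.
\end{itemize}
The children of a middle gate are low or middle. Any path of middle gates extends to a path that starts and ends at $\oplus$-gates, so it contains at most $g$ gates of type $\land/\lor$.

\subsubsection*{First step}

We simplify the low gates. Apply $d$ successive $1/(10\ell)$-random restrictions. Suppose that after $j-1$ rounds all low gates of depth less than $j$ have decision trees of depth at most $\ell$. Then a low gate of depth $j$ is a DNF or CNF of width $\ell$. By Lemma~\ref{lem:switch}, it has such a tree after round $j$, except with probability $2^{-\ell}$. So after $d$ rounds all low gates have such trees, except with probability $s2^{-\ell}\leq1/s$.

Next apply an $m^{-1/3}$-random restriction. By Lemma~\ref{lem:switch} and \eqref{eq:small}, a given low gate now has decision tree depth more than $t$ with probability at most $(5\ell m^{-1/3})^t\leq m^{-t/4}\leq s^{-2}$.

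Overall, each variable stays free with probability at least $m^{-1/2}$. The probability that some bottom $\oplus$-gate of $F_h$ has no free variable is thus at most $ne^{-\sqrt m}\leq1/m$. In each bottom $\oplus$-gate, keep the first free variable and set the others to uniform bits.

The three failure probabilities sum to at most $3/m$. A uniform assignment to the remaining variables completes the restriction to a uniform input. By averaging we can fix the restriction so that, after negating some of the remaining variables,
\begin{itemize}
\item $F_h$ becomes $f=\oplus_B\circ A_h$, where $B=m^{h+2}$;
\item every low gate has $\F_2$-degree at most $t$;
\item $C$ agrees with $f$ on at least a $1/2+m^{-1/2}-3/m$ fraction of inputs.
\end{itemize}

\subsubsection*{Second step}

Replace each middle $\land/\lor$ gate by the random $\F_2$-polynomial of Lemma~\ref{lem:poly}, and compose these with the exact polynomials of the low gates. Parity gates and negations do not raise the degree. Hence every low or middle gate $u$ receives a random function $p_u$, with values in $\bool$, of $\F_2$-degree at most $t\ell^g=k$.

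\subsubsection*{Third step}

Every high gate is an $\land/\lor$ of at most $2s$ possibly negated gates. Replace it by the random \emph{integer} polynomial of Lemma~\ref{lem:poly}, which has degree at most $c_0\ell^2$. Composing these over $\mathbb{Z}$ expresses the output as a random integer polynomial $Q$, of degree at most $K$, in the values of the low and middle gates. Define
\[
P~=~1-2\,Q\big((p_u)_u\big).
\]
By Lemma~\ref{lem:weight} we always have $\wt(P)\leq kK$.

Fix an input $x$. Except with probability $s2^{-\ell}\leq1/m$, each random polynomial chosen in the last two steps is correct on the true values of its gate's children. In that case $P(x)=(-1)^{C(x)}$. We can therefore fix the random choices so that
\begin{equation}\label{eq:agree}
\Pr_x\big[P(x)=(-1)^{f(x)}\big]~\geq~1/2+m^{-1/2}-4/m.
\end{equation}

\subsubsection*{Final step}

By Lemma~\ref{lem:rank} and \eqref{eq:k}, the function $A_h$ has degree at least $2k$, and $\rho(A_h)\geq1/m$. Apply Lemma~\ref{lem:key} with $r=D^hm^{h-1}$ and $B=m^{h+2}$. Using \eqref{eq:small}, we get
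\[
\Pr_x\big[P(x)=(-1)^{f(x)}\big]~\leq~\frac12+(K+1)\frac{D^{h/2}}{2m}~\leq~\frac12+D^{h/2}m^{-2/3}.
\]
For large $D$ this contradicts \eqref{eq:agree}, and the lower bound follows.

\subsection{Proof of Lemma~\ref{lem:rank}}

Let $A$ and $A'$ be nonconstant functions on disjoint sets of variables. The leading form of $A\land A'$ is $\widehat A\widehat{A'}$, and multiplication by it is the tensor product of the two multiplication maps. So degrees add, and
\[
\rho(A\land A')~=~\rho(A)\rho(A').
\]

\begin{claim}
If $A$ and $A'$ have the same degree, then $1-2\rho(A\oplus A')=(1-2\rho(A))(1-2\rho(A'))$.
\end{claim}
\begin{proof}
Let $M$ and $M'$ be the two multiplication maps. A form of positive degree squares to zero in $\Lambda$, because the characteristic is $2$. So the Jordan blocks of $M$ have size $1$ or $2$, and $1-2\rho(A)$ is the fraction of the dimension taken up by blocks of size $1$. The same holds for $M'$.

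The leading form of $A\oplus A'$ is $\widehat A+\widehat{A'}$, which acts as $M\otimes I+I\otimes M'$. On the tensor product of two blocks of size $1$, this map is zero. On the product of blocks of sizes $1$ and $2$, it has rank $1$. On the product of two blocks of size $2$, it is multiplication by $x+y$ on $\F_2[x,y]/(x^2,y^2)$, which has rank $2$. Hence the numbers of blocks of size $1$ multiply.
\end{proof}

A single variable has $\rho=1/2$, so $\rho(A_1)=2^{-D}\geq1/m$. If $\rho(A_j)\geq1/m$, then the claim gives
\[
\rho(\oplus_m\circ A_j)~\geq~\tfrac12\big(1-(1-2/m)^m\big)~\geq~\tfrac12(1-e^{-2})~\geq~\tfrac14.
\]
Thus $\rho(A_{j+1})\geq4^{-D}=1/m$. The degree of $A_{j+1}$ is $D$ times that of $A_j$.\qed

\subsection{The upper bound}

Let $j=\lceil(h+1)/(g+1)\rceil$, so that $2\leq j\leq h+1$ and $h\leq(j-1)+gj$. Split the $h$ layers of $\land$-gates in $F_h$ into a bottom group of $j-1$ layers and at most $g$ further groups of at most $j$ consecutive layers each.

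A group of $i$ layers consists of subformulas of type $\oplus\circ\land\circ\cdots\circ\oplus\circ\land$ whose leaves are $\oplus$-gates. Multiply out each subformula as a polynomial in its leaves. The result has degree $D^i$ and at most
\[
m^{h+2}\cdot m^{D+D^2+\cdots+D^{i-1}}~=~2^{O(D^i)}
\]
monomials. In the bottom group, multiply out the leaves as well. This costs a further factor of $m^{D^{j-1}}=2^{O(D^j)}$. The new circuit has size $2^{O(D^j)}$ and consists of at most $g+1$ repetitions of $\oplus\circ\land$. Its lowest $\land$-layer lies below all $\oplus$-gates, so its span is at most $g$.\qed

\section{Low weight implies low agreement}\label{sec:key}

It remains to prove Lemma~\ref{lem:key}. We first construct bases in which weights can be read off coordinate by coordinate (Section~\ref{sec:bases}). We then study one copy of $A$ (Section~\ref{sec:block}) and finally combine the $B$ copies (Section~\ref{sec:proof}). All spaces of functions are over $\Q$.

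\subsection{Orthogonal bases}\label{sec:bases}

Call a basis $(e_i)$ of a space of functions \emph{orthogonal} if
\[
\textstyle\wt\big(\sum_ic_ie_i\big)~=~\max_i\wt(c_ie_i)\qquad\text{for all }c_i\in\Q.
\]
The monomials are orthogonal by the definition of weight.

\begin{claim}[Exchange]\label{clm:exchange}
Let $(e_i)$ be orthogonal and let $e=\sum_ic_ie_i\neq0$ satisfy $\wt(e)=\wt(c_je_j)$. Replacing $e_j$ by $e$ gives another orthogonal basis.
\end{claim}
\begin{proof}
Since $c_j\neq0$, we get a basis. Let $F=ae+G$ with $G$ in the span of the $e_i$, $i\neq j$. The $e_j$-coordinate of $F$ shows that $\wt(F)\geq\wt(ac_je_j)=\wt(ae)$. Then $G=F-ae$ shows that $\wt(G)\leq\wt(F)$. Hence $\wt(F)=\max\{\wt(ae),\wt(G)\}$.
\end{proof}

The next lemma is a standard fact about ultrametric norms~\cite{GI63}. We include the proof, which is Gaussian elimination.

\begin{lemma}\label{lem:basis}
Let $U\colon V\to V'$ be a linear isomorphism between spaces of functions that have orthogonal bases. Then $V$ has an orthogonal basis $(e_i)$ such that $(Ue_i)$ is also orthogonal.
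\end{lemma}
\begin{proof}
We use induction on the dimension. Take orthogonal bases $(e_j)$ of $V$ and $(f_i)$ of $V'$, and write $Ue_j=\sum_iu_{ij}f_i$. Reorder them so that $\wt(u_{ij}f_i)-\wt(e_j)$ is largest at $(i,j)=(1,1)$. In particular $u_{11}\neq0$.

Comparing entries of the first column gives $\wt(Ue_1)=\wt(u_{11}f_1)$. By Claim~\ref{clm:exchange}, the basis $(Ue_1,f_2,f_3,\ldots)$ is orthogonal. Comparing entries of the first row gives $\wt((u_{1j}/u_{11})e_1)\leq\wt(e_j)$. For $j\geq2$ put $e_j'=e_j-(u_{1j}/u_{11})e_1$. By repeated use of Claim~\ref{clm:exchange}, the basis $(e_1,e_2',e_3',\ldots)$ is orthogonal.

Now $U$ maps the span of $e_2',e_3',\ldots$ onto the span of $f_2,f_3,\ldots$. Apply the induction hypothesis to these two spaces and add $e_1$ to the resulting basis.
\end{proof}

Let $U\colon\bool^N\to\{\pm1\}$ act by multiplication on the space of all functions. We call a basis as in Lemma~\ref{lem:basis} \emph{adapted} to $U$, and we call $\delta_i=\wt(Ue_i)-\wt(e_i)$ the \emph{shift} of $e_i$. For $F=\sum_ic_ie_i\neq0$ we have $\wt(UF)=\max_i(\wt(c_ie_i)+\delta_i)$. Therefore
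\begin{equation}\label{eq:shift}
\min_{i\colon c_i\neq0}\delta_i~\leq~\wt(UF)-\wt(F)~\leq~\max_{i\colon c_i\neq0}\delta_i.
\end{equation}

\begin{lemma}\label{lem:tensor}
Let $x$ and $y$ be disjoint sets of variables. If $(e_i(x))$ is adapted to $U(x)$ with shifts $\delta_i$, and $(e_j'(y))$ is adapted to $U'(y)$ with shifts $\delta_j'$, then $(e_ie_j')$ is adapted to $UU'$ with shifts $\delta_i+\delta_j'$.
\end{lemma}
\begin{proof}
Let $G_i(y)=\sum_TG_{i,T}\,y^T$ be any functions. Grouping by monomials in $y$ and using orthogonality of $(e_i)$,
\[
\textstyle\wt\big(\sum_ie_iG_i\big)~=~\max_T\Big(|T|+\wt\big(\sum_iG_{i,T}\,e_i\big)\Big)~=~\max_i\big(\wt(e_i)+\wt(G_i)\big).
\]
Expanding each $G_i$ in the basis $(e_j')$ shows that the products $e_ie_j'$ are orthogonal and have weights $\wt(e_i)+\wt(e_j')$. The same argument applies to the bases $(Ue_i)$ and $(U'e_j')$.
\end{proof}

\subsection{Shifts of one block}\label{sec:block}

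\begin{lemma}\label{lem:block}
Let $A\colon\bool^r\to\bool$ have $\F_2$-degree $\Delta\geq2k$. In any basis adapted to $U=(-1)^A$, at least a $\rho(A)/(r+1)$ fraction of the shifts are $\geq k$, and at least the same fraction are $\leq-k$.
\end{lemma}
\begin{proof}
Multiplication by $\widehat A$ maps the degree-$j$ part of $\Lambda$ to the degree-$(j+\Delta)$ part. For some $j\in\{0,\ldots,r\}$ its rank on the degree-$j$ part is therefore at least $2^r\rho(A)/(r+1)$. Choose at least this many monomials $x^T$ of degree $j$ whose images $\widehat Ax^T$ are linearly independent over $\F_2$. Let $W$ be the span of these monomials over $\Q$.

We claim that
\begin{equation}\label{eq:gain}
\wt(UF)~\geq~\wt(F)+k\qquad\text{for all nonzero }F\in W.
\end{equation}
Scaling $F$ changes both sides equally, so assume that its coefficients are integers and not all even. Then $\wt(F)=j$. Let $\overline F\in\Lambda$ be the reduction of $F$ modulo $2$. The function $AF$ is integer-valued, so its multilinear coefficients are integers. Modulo $2$, its part of degree $j+\Delta$ is $\widehat A\,\overline F$, which is nonzero by the choice of monomials. So $AF$ has an odd coefficient on some monomial of degree $j+\Delta$. This monomial does not occur in $F$, and hence its coefficient $c$ in $UF=F-2AF$ has $v(c)=1$. It follows that $\wt(UF)\geq j+\Delta-k\geq j+k$, which proves \eqref{eq:gain}.

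By \eqref{eq:shift} and \eqref{eq:gain}, the span of the basis vectors with shift $<k$ meets $W$ only in $0$. So at least $\dim W$ shifts are $\geq k$. Since $U^2=1$, inequality \eqref{eq:gain} also gives $\wt(UG)\leq\wt(G)-k$ for all nonzero $G\in UW$. By the same argument, at least $\dim W$ shifts are $\leq-k$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}\label{sec:proof}

Let $U=(-1)^f$. Take a basis adapted to $(-1)^A$ and form all products over the $B$ blocks. By Lemma~\ref{lem:tensor} this gives a basis adapted to $U$. The shift $Z$ of a uniformly random basis vector is a sum of $B$ independent shifts of one block. Let $\eta=\Pr[\,|Z|\leq kK\,]$.

\begin{claim}\label{clm:dim}
$\Pr_x[P(x)=U(x)]\leq(1+\eta)/2$.
\end{claim}
\begin{proof}
Let $S=\{x:P(x)=U(x)\}$, and let $V$ be the space of functions supported on $S$, so that $\dim V=|S|$. For $F\in V$ we have $UF=PF$, and hence $\wt(UF)\leq\wt(F)+kK$ by Lemma~\ref{lem:weight}. Applying this to $UF\in V$ gives $\wt(F)\leq\wt(UF)+kK$.

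Let $W_+$ and $W_-$ be the spans of the basis vectors with shift $>kK$ and with shift $<-kK$, respectively. By \eqref{eq:shift}, each of them meets $V$ only in $0$. One of them has dimension at least $2^{Br}(1-\eta)/2$. Therefore $|S|\leq2^{Br}(1+\eta)/2$.
\end{proof}

\begin{claim}\label{clm:anti}
$\eta\leq(K+1)\sqrt{(r+1)/(2\rho(A)B)}$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:block}, the basis of one block contains $\alpha2^r$ disjoint pairs, for some $\alpha\geq\rho(A)/(r+1)$, each consisting of a vector with shift $\geq k$ and a vector with shift $\leq-k$. Choose a uniform basis vector in each block. Reveal the vector if it is unpaired, and otherwise reveal only its pair. The number $J$ of blocks with a paired vector is binomial with parameters $B$ and $2\alpha$.

Given what was revealed, $Z=z\pm a_1\pm\cdots\pm a_J$, where $z$ is fixed, each $a_i\geq k$, and the signs are independent and uniform. We now use Erd\H{o}s's argument for the Littlewood--Offord problem~\cite{Erd45}. Changing a sign from $-$ to $+$ increases $Z$ by at least $2k$. So the sign patterns that put $Z$ in a given half-open interval of length $2k$ form an antichain. By Sperner's theorem, their total probability is at most $\binom{J}{\lfloor J/2\rfloor}2^{-J}\leq(J+1)^{-1/2}$. The interval $[-kK,kK]$ is covered by $K+1$ such intervals. Since $\mathbb{E}[1/(J+1)]\leq1/(2\alpha B)$, Jensen's inequality gives
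\[
\eta~\leq~(K+1)\,\mathbb{E}\big[(J+1)^{-1/2}\big]~\leq~\frac{K+1}{\sqrt{2\alpha B}}.\qedhere
\]
\end{proof}

Claims~\ref{clm:dim} and~\ref{clm:anti} together prove Lemma~\ref{lem:key}, and with it Theorem~\ref{thm:main}.\qed

\end{document}
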